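\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\a{\mathbf{a}}
\def\e{\mathbf{e}}
\def\en{\mathsf{e}}
\def\QQ{\mathcal{Q}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\def\NN{\mathcal{N}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{Vortex junctions for the self-dual abelian Higgs equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract.} We study entire solutions of the self-dual abelian Higgs equations in $\R^3$ with linear energy growth. Minimizing a renormalized energy in a class with dihedral symmetry, we obtain for every $k\ge2$ a one parameter family of solutions in which $2k$ vortex lines meet. By a mountain pass argument we show that every stationary cone made of four distinct rays is the blow-down of a solution. This completes the list of the blow-downs with at most four ends. We also find critical points on flat tori, with bounded energy and bounded Morse index, which concentrate on a geodesic net containing no closed geodesic.}

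\medskip
\noindent{\scriptsize{\bf Mathematics Subject Classification:} 35J47, 35Q56, 35B08, 35B40, 49Q20, 53C22.}

\section{Introduction}

We consider the self-dual abelian Higgs system
\begin{equation}\label{eq}
-D\cdot Du=\tfrac12(1-|u|^2)u,\qquad \curl B=\langle iu,Du\rangle\qquad\hbox{on }\R^3,
\end{equation}
where $u:\R^3\to\C$, $A:\R^3\to\R^3$, $D=\nabla-iA$, $B=\curl A$, and $\langle\cdot,\cdot\rangle$ is the real scalar product of $\C$. These are the Euler--Lagrange equations of
\[
E(u,A;\Omega)=\int_\Omega\en\,dx,\qquad \en=|Du|^2+|B|^2+\tfrac14(1-|u|^2)^2,
\]
which is invariant under the gauge transformations $(u,A)\mapsto(e^{i\phi}u,A+\nabla\phi)$.

The system describes flux tubes in superconductors at the border between type I and type II, as well as cosmic strings. Its basic solution is the straight vortex, which has energy $2\pi$ per unit length. It is also a tool in geometry. A.~Pigati and D.~Stern \cite{PS} proved that on a closed manifold the critical points with bounded energy of
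\[
E_\varepsilon=\int|Du|^2+\varepsilon^2|B|^2+\tfrac1{4\varepsilon^2}(1-|u|^2)^2
\]
concentrate, as $\varepsilon\to0$, on a stationary integral varifold of codimension two. In dimension three this is a geodesic net. In the same way, if a solution of \eqref{eq} satisfies $E(u,A;B_R)\le CR$, then the measures $\frac1{2\pi}R^2\en(Rx)\,dx$ converge along subsequences $R\to\infty$ to cones
\begin{equation}\label{cone}
K=\sum_i\theta_i\,\HH^1|_{\R_+\a_i},\qquad |\a_i|=1,\quad\theta_i\in\mathbb N,\quad\sum_i\theta_i\a_i=0 .
\end{equation}
We call $\sum\theta_i$ the number of ends of $K$. When the whole family converges we call $K$ the \emph{blow-down} of the solution.

The regular part of this picture is well understood. Non degenerate smooth minimal submanifolds do occur as limits, by \cite{DP} and \cite{BdP}. G.~De Philippis, A.~Halavati and A.~Pigati \cite{DHP} showed that a solution of \eqref{eq} with two ends is a straight vortex. Further entire solutions were constructed in $\R^4$ in \cite{LMWW}. On the singular points of the limit nets much less is known. In fact we are not aware of any solution of \eqref{eq} with linear energy growth which is not invariant along a direction.

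For the Allen--Cahn equation on surfaces, where the limits are again geodesic nets, the singular points have been studied in depth. In the plane there are solutions with four ends for every angle, see \cite{KLP} and \cite{GLW}, and their blow-downs are pairs of lines. C.~Mantoulidis \cite{M} proved that solutions of Morse index one concentrate on unions of closed geodesics. O.~Chodosh and C.~Mantoulidis \cite{CM} obtained the same conclusion, for the sine-Gordon potential, under any bound on the index. In codimension two, the closest results concern the Ginzburg--Landau equation without magnetic field. M.~Caselli and N.~Picenni \cite{CP} found a solution in $\R^3$ vanishing on two orthogonal lines, and A.~Aftalion and L.~Nguyen \cite{AN} found solutions in cylinders vanishing on several coplanar lines.

In all these examples the junctions are crossings of straight lines. One is then led to ask which cones \eqref{cone} come from solutions of \eqref{eq}, and whether a bound on the Morse index forces the nets of \cite{PS} to be unions of closed geodesics, as in \cite{CM}. We answer the first question completely for cones with at most four ends, and the second one in the negative.

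\bigskip
To state the results, given $k\ge2$ and $\alpha\in(0,\frac\pi2]$ we let $K_{k,\alpha}$ be the cone with multiplicity one generated by
\[
\a_m=\big(\sin\alpha\cos\tfrac{m\pi}k,\ \sin\alpha\sin\tfrac{m\pi}k,\ (-1)^m\cos\alpha\big),\qquad m=0,\dots,2k-1 .
\]
If $k$ is even and $\alpha\ne\frac\pi2$, this cone contains no line.

\begin{Theorem}\label{T1}
For every $k\ge2$ and $\alpha\in(0,\frac\pi2]$ there is a solution of \eqref{eq} with blow-down $K_{k,\alpha}$. Its modulus and its energy density are invariant under the reflections in the $k$ vertical planes which contain the rays.
\end{Theorem}

\begin{Theorem}\label{T2}
A nonzero cone \eqref{cone} with at most four ends is the blow-down of a solution of \eqref{eq} if and only if it is a line of multiplicity one or two, or it consists of four distinct rays.
\end{Theorem}

Up to isometries, the cones with four distinct rays form a two parameter family, whose general element has neither a plane of symmetry nor a line. All the solutions we construct have finite Morse index and approach straight vortices exponentially fast along their ends (Proposition \ref{P:ends}).

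Next, let $S_i$ be the rotation by $\pi$ about the $x_i$ axis. For $P=(p_1,p_2,p_3)\in(0,\infty)^3$ we set
\[
\Lambda=\{(4p_1n_1,4p_2n_2,4p_3n_3)\,|\,n_i\in\Z,\ n_1+n_2+n_3\hbox{ even}\},\qquad \T=\R^3/\Lambda .
\]
We denote by $N\subset\T$ the net with vertices $0$ and $2P$ and with edges $[0,2P]$ and $[0,2S_iP]$, $i=1,2,3$. It is a stretched diamond lattice of length $8|P|$. No two edges are opposite at a vertex, so $N$ contains no closed geodesic.

\begin{Theorem}\label{T3}
For almost every $P$ there are a Hermitian line bundle over $\T$ and, for all small $\varepsilon$, critical points of $E_\varepsilon$ whose Morse index is bounded independently of $\varepsilon$ and whose energy densities converge to $2\pi\HH^1|_N$.
\end{Theorem}

We do not compute the index, and we leave open the existence problem for general cones with six or more ends. If $x_3$ is read as time, the cone $K_{2,\alpha}$ is a static counterpart of the right angle scattering of vortices \cite{R}.

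\bigskip
Our starting point is the method by which F.~Alessio and P.~Montecchiari \cite{AM} obtained three dimensional solutions of Allen--Cahn systems. They subtract from the energy the contribution of the lower dimensional minimizers, minimize what remains under dihedral symmetry, and control the asymptotic behaviour through a convexity inequality coming from non degeneracy. Here the lower dimensional minimizers are planar vortices. They are tilted with respect to the axis of symmetry, and they could lower the energy without bound by reconnecting. What prevents this in the symmetric class is the quantization of the phase along vertical lines, which takes the place of the discreteness assumption of \cite{AM}.

For cones without planes of symmetry the same quantization determines a mountain pass level between the two ways of reconnecting four rays. The idea of finding solutions with four ends by a mountain pass is taken from \cite{GLW}. The use of almost every $P$ is related to the differentiation of min-max values in \cite{MNS}.

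Section 2 recalls the known results we use and shows that certain cones persist down to bounded scales. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections 3, 4 and 5 respectively.

\begin{Remark}\label{R:id}
We fix some notation and identities. Let $F_{ik}=\partial_iA_k-\partial_kA_i$ and
\[
j=\langle iu,Du\rangle,\qquad J=\curl(A+j),\qquad T_{ik}=\en\,\delta_{ik}-2\langle D_iu,D_ku\rangle-2\sum_lF_{il}F_{kl}.
\]
Then $J_3=2\langle iD_1u,D_2u\rangle+(1-|u|^2)B_3$, and Bogomolny's identity reads
\[
\en-J_3=|D_1u+iD_2u|^2+\big(B_3-\tfrac12(1-|u|^2)\big)^2+|D_3u|^2+B_1^2+B_2^2 .
\]
Rotating the coordinates we get $|J|\le\en$ and, for every unit vector $\tau$,
\begin{equation}\label{tilt}
\en-T(\tau,\tau)=2|D_\tau u|^2+2|B\times\tau|^2,\qquad |J\times\tau|^2\le C\en\,(\en-T(\tau,\tau)).
\end{equation}
We always have $\dv J=0$, and $\dv T=0$ for solutions.
\end{Remark}

\section{Two dimensional solutions and limits at large scale}

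In this section we collect the properties of planar vortices and of rescaled solutions needed in the sequel.

In polar coordinates $(\sigma,\theta)$ the planar vortex is $V=(f(\sigma)e^{i\theta},\beta(\sigma)\nabla\theta)$, where $f,\beta\to1$ exponentially. It satisfies $\en=J_3$ and $\int_{\R^2}\en=2\pi$. There are also planar solutions of degree two, with energy $4\pi$ (see \cite{JT}). A \emph{straight vortex} is obtained from $V$ by an isometry of $\R^3$ and a change of gauge.

\begin{Remark}\label{R:gap}
Let $(u,A)$ be a solution and $\psi=(v,a)$ a perturbation. Adding $\int(\dv a-\langle iu,v\rangle)^2$ to the quadratic term in the expansion of $E$, we obtain
\[
\QQ(\psi)=\int|Dv|^2+|\nabla a|^2+|u|^2|a|^2+\tfrac12(3|u|^2-1)|v|^2-4a\cdot\langle Du,iv\rangle .
\]
Let $\LL$ be the associated operator. Differentiating \eqref{eq} we see that the fields $\psi_i=(D_iu,(F_{ik})_k)$ satisfy $\LL\psi_i=0$. For the planar vortex, the two dimensional form $\QQ$ is coercive on the $L^2$ orthogonal complement of $\psi_1,\psi_2$ (see \cite{St}, \cite{GS}).
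\end{Remark}

\begin{Remark}\label{R:adm}
We say that a solution of \eqref{eq} is \emph{admissible} if
\[
w:=1-|u|^2\ge0,\qquad |B|\le w/2,\qquad |Du|\le w .
\]
Solutions with linear energy growth are admissible \cite[Section 4]{DHP}. So are lifts of solutions on flat tori with $u\not\equiv0$, by the maximum principle applied in turn to $|u|^2$ and to
\[
\Delta(|B|-\tfrac w2)\ge|u|^2(|B|-\tfrac w2),\qquad \Delta(|Du|-w)\ge|u|^2(|Du|-w)+|Du|(2|Du|-\tfrac32w).
\]
For admissible solutions $\mathrm{tr}\,T\ge\en$, and so $R^{-1}E(u,A;B_R(x))$ is non decreasing in $R$. Let
\[
Z=\{|u|^2\le5/6\}.
\]
Outside $Z$ we have $\Delta w\ge w/2$. Hence
\begin{equation}\label{decay}
\en(x)\le Ce^{-c\dist(x,Z)},
\end{equation}
and by elliptic estimates the same holds for the covariant derivatives of $Du$ and $B$. We also recall that admissible solutions, as well as solutions with $|u|\le1$ and locally bounded energy, are compact in $C^\infty_{loc}$ modulo gauge. This follows from elliptic regularity in local Coulomb gauges.
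\end{Remark}

We will use the following two results. The first is \cite[Theorem 1.1 and Section 6]{PS}, in the local form stated in \cite[Section 4]{DHP}. The second is the case $n=3$ of the rigidity theorem of \cite{DHP}.

\begin{Theorem}\label{T:PS}
Let $(u_n,A_n)$ be admissible and $R_n\to\infty$. Assume that the measures $\frac1{2\pi}R_n^2\en_n(R_nx)dx$ are locally bounded in an open set. Along a subsequence they converge there to the weight $\mu$ of a stationary integral $1$-varifold, with unit tangent $\tau$. The same rescalings of $T_n$ and $J_n$ converge to $\tau\otimes\tau\,\mu$ and to an integral cycle $\Gamma$ with $|\Gamma|\le\mu$. The sets $Z_n/R_n$ converge locally to $\spt\mu$ in the Hausdorff sense.
\end{Theorem}

\begin{Theorem}\label{T:DHP}
A solution of \eqref{eq} such that $E(u,A;B_R)/R\to4\pi$ is a straight vortex.
\end{Theorem}

We call $(\mu,\Gamma)$ a \emph{limit at scale $R_n$}. By \cite{AA}, $\mu$ is a locally finite net of segments with integer multiplicities, balanced at each vertex. On each edge $\Gamma$ has a constant multiplicity, which we call the \emph{flux}.

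The quantization along vertical lines is expressed by the next Lemma.

\begin{Lemma}\label{L:phase}
Assume that along a vertical line one of the following holds:
\begin{itemize}
\item[$(i)$] $(u,A)$ is periodic with period at least $1$. In this case we integrate over a period and set $\vartheta=0$.
\item[$(ii)$] $|u|=1$ and $D_3u=0$ for $|x_3|$ large, and $u(+\infty)=e^{i\vartheta}u(-\infty)$.
\end{itemize}
Then $\Phi=\int(A+j)_3\,dx_3$ satisfies $\dist(\Phi,\vartheta+2\pi\Z)\le C\int\en\,dx_3$.
\end{Lemma}
\begin{proof}
We can assume that $\int\en\,dx_3$ is small. Then $|u|$ is close to $1$ at some point. Since $|1-|u|^2|\,|D_3u|\le\en$, it follows that $|u|\ge\frac12$ on the whole line. Writing $u=|u|e^{i\phi}$ we have $(A+j)_3=\partial_3\phi-(1-|u|^2)(\partial_3\phi-A_3)$, and the last term is bounded by $2\en$.
\end{proof}

We now show that some cones, once seen at a large scale, are seen at all the smaller ones. For $P=(p_1,p_2,p_3)$ with $p_1,p_2>0$ and $p_3\ge0$, we denote by $K_P$ the cone with multiplicity one generated by $P,S_3P,S_1P,S_2P$.

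\begin{Lemma}\label{L:persist}
Let $(u_n,A_n)$ be admissible and assume that their limit at scale $R_n$ coincides in $B_4$ with a cone $K$. Assume moreover one of the following.
\begin{itemize}
\item[$(a)$] $K$ is a line of multiplicity one and $0\in Z_n$.
\item[$(b)$] $K=K_P$, the outward flux is $1$ along $P,S_3P$ and $-1$ along $S_1P,S_2P$, and $\en_n$ is invariant under $S_1,S_2,S_3$.
\end{itemize}
Then:
\begin{itemize}
\item[$(i)$] for every $\delta>0$ there is $d_0$ such that, for $n$ large, $\dist(x,K)\le\delta|x|$ whenever $x\in Z_n$ and $d_0\le|x|\le R_n$;
\item[$(ii)$] if $\rho_n\to\infty$ and $\rho_n/R_n\to0$, the limit at scale $\rho_n$ is $K$;
\item[$(iii)$] every $C^\infty_{loc}$ limit of $(u_n,A_n)$ has blow-down $K$.
\end{itemize}
Moreover, in any limit given by Theorem \ref{T:PS}, the edges of multiplicity one have flux $\pm1$.
\end{Lemma}
\begin{proof}
Let $\a_1,\dots,\a_m$ be the unit generators of $K$ and $\gamma_i$ the outward fluxes. Fix $\delta$ small. Let $\chi_i$ be $0$-homogeneous cut-off functions with disjoint supports, with $\chi_i=1$ where $|x/|x|-\a_i|\le2\delta$. Let $\rho_n^*$ be the largest value of $|x|$ among the points $x\in Z_n\cap\overline B_{3R_n}$ with $\dist(x,K)\ge\delta|x|$, or $\rho_n^*=1$ if there is no such point outside $B_1$. By Theorem \ref{T:PS}, $\rho^*_n/R_n\to0$.

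Let $\eta_\rho(x)=\eta(|x|/\rho)$, where $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. We define the force and the flux through the $i$-th end by
\[
\mathbf t_i(\rho)=-\frac1{2\pi}\int\chi_i\,T_n\nabla\eta_\rho,\qquad g_i(\rho)=-\frac1{2\pi}\int\chi_i\,J_n\cdot\nabla\eta_\rho .
\]
Since $\dv T_n=0$, we have $2\pi(\mathbf t_i(R_n)-\mathbf t_i(\rho))=\int(\eta_{R_n}-\eta_\rho)T_n\nabla\chi_i$, and similarly for $g_i$. If $\rho\ge2\rho_n^*$, then $\dist(x,Z_n)\ge c|x|$ on the support of the integrand. By \eqref{decay} and Theorem \ref{T:PS},
\begin{equation}\label{force}
|\mathbf t_i(\rho)-\a_i|+|g_i(\rho)-\gamma_i|\le Ce^{-c\rho}+o(1)\qquad\hbox{for }2\rho_n^*\le\rho\le R_n .
\end{equation}

Let now $\rho_n\ge\rho_n^*$, $\rho_n\to\infty$, $\rho_n/R_n\to0$, and let $\mu$ be a limit at scale $\rho_n$. By monotonicity $\mu(B_s)\le ms$, so a tangent cone of $\mu$ at infinity has at most $m$ ends. By \eqref{force}, its rays in $\{\chi_i=1\}$, counted with multiplicity, have sum $\a_i$. Therefore this tangent cone is $K$, and the fluxes at infinity are the $\gamma_i$.

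We claim that $\mu=K$. Once this is proved, $\rho_n^*$ is bounded: otherwise we could take $\rho_n=\rho_n^*$ along a subsequence, and $\spt\mu$ would contain a point outside $K$. This gives $(i)$ and $(ii)$. The estimate \eqref{force} and the energy bound pass to a $C^\infty_{loc}$ limit, and the argument above gives $(iii)$, with the same fluxes $\gamma_i$.

In case $(a)$, $\mu$ has density one at infinity and $0\in\spt\mu$. By monotonicity it is a cone, so $\mu=K$. By $(iii)$ and Theorem \ref{T:DHP}, the $C^\infty_{loc}$ limits are straight vortices, and hence $\gamma_i=\pm1$. The last statement of the Lemma follows by applying case $(a)$ around points of $Z_n$ which approach, after rescaling, an interior point of the edge.

In case $(b)$, $\mu$ has density two at infinity. If it has density at least two at some point, it is a cone with vertex at that point, and then $\mu=K$ by symmetry. If not, all its edges have multiplicity one and all its vertices are triple. Since these edges have flux $\pm1$ and $\Gamma$ is a cycle, there are no vertices, and $\mu$ consists of two lines. Then an end with flux $1$ is opposite to an end with flux $-1$. This is impossible because $p_1,p_2>0$.
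\end{proof}

\section{Three dimensional solutions with dihedral symmetry}

In this section we fix $k\ge2$ and $\alpha\in(0,\frac\pi2]$ and we prove Theorem \ref{T1}. We first build a model pair, with respect to which the energy will be renormalized.

Let $\zeta\in\C$ be the stereographic coordinate of $x/|x|$ which vanishes at $\e_3$, let $b=\tan\frac\alpha2$, and set
\[
\Theta=\arg\frac{\zeta^k-b^k}{\zeta^k+b^{-k}} .
\]
The map $e^{i\Theta}$ is smooth outside $K_{k,\alpha}$ and equals $\mp1$ at $\pm\e_3$. Let $(\sigma_m,\theta_m)$ be polar coordinates around the $m$-th ray, oriented by $(-1)^m\a_m$. Then $\Theta-\theta_m$ is smooth near that ray, away from the origin.

Near the $m$-th ray we define
\[
u_0=f(\sigma_m)e^{i\Theta},\qquad A_0=\nabla\Theta-(1-\beta(\sigma_m))\nabla\theta_m ,
\]
which is a straight vortex. We multiply $1-f$ and $1-\beta$ by a symmetric $0$-homogeneous cut-off function supported near the rays, so that $(u_0,A_0)=(e^{i\Theta},\nabla\Theta)$ elsewhere. Finally we multiply $u_0$ and $A_0$ by a radial cut-off function vanishing near the origin.

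Let $M$ be any of the $k$ reflections in Theorem \ref{T1}, and let $S$ be the half turn $\zeta\mapsto e^{i\pi/k}/\zeta$. We call a pair \emph{symmetric} if, viewing $A$ as a $1$-form,
\[
u\circ M=\bar u,\quad M^*A=-A,\qquad u\circ S=-\bar u,\quad S^*A=-A .
\]
The model is symmetric, and every continuous symmetric pair has $u(0)=0$. On symmetric compactly supported perturbations of the model we consider the renormalized functional
\[
\varphi(u,A)=\int_{\R^3}\en(u,A)-\en(u_0,A_0)\,dx .
\]

To bound $\varphi$ from below, we divide $\R^3$ into $2k$ congruent wedges around the $x_3$ axis, centred at the half planes which contain the rays. We call these half planes \emph{walls}. In the $m$-th wedge we let $\mathbf h=(\cos\frac{m\pi}k,\sin\frac{m\pi}k,0)$ and use the coordinates $r=x\cdot\mathbf h$, $s=x\cdot(\e_3\times\mathbf h)$ and $x_3$. Thus $|s|<\kappa r$ with $\kappa=\tan\frac\pi{2k}$. We set
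\[
\chi=1-\frac{s^2}{\kappa^2r^2},\qquad \xi=\en-\cos\alpha\,J_3-\chi\sin\alpha\,|J\cdot\mathbf h|,\qquad y_m(r)=\iint\chi\,|J\cdot\mathbf h|\,ds\,dx_3-2\pi .
\]
Since $|J|\le\en$ and $|\cos\alpha\,\e_3\pm\chi\sin\alpha\,\mathbf h|\le1-\frac12(1-\chi)\sin^2\alpha$, we have
\begin{equation}\label{xi}
\xi\ge\tfrac12\sin^2\alpha\,(1-\chi)\,\en\ge0 .
\end{equation}

\begin{Lemma}\label{L:lower}
There is $C>0$ such that every smooth, symmetric, compactly supported perturbation of the model satisfies
\[
\int_{\R^3}\xi\,dx+\sum_m\int_0^\infty|y_m|\,dr\le C(\varphi(u,A)+C).
\]
\end{Lemma}
\begin{proof}
In the $m$-th wedge the model differs by $O(e^{-c|x|})$ from a straight vortex with $J=(-1)^m\en\,\a_m$. Therefore its quantities $\xi^0$ and $y_m^0$ satisfy $\iint\xi^0\,ds\,dx_3+|y^0_m|\le C/(1+r^2)$. Moreover $J-J_0$ is the curl of a compactly supported field, so that $\int(J-J_0)_3=0$. Setting $\xi_m(r)=\iint\xi\,ds\,dx_3$ we obtain
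\[
\sum_m\int_0^\infty\xi_m+\sin\alpha\,y_m\,dr\le\varphi(u,A)+C .
\]
It is then enough to prove that
\begin{equation}\label{ym}
y_m(r)\ge-\tfrac12\xi_m(r)-\frac C{1+r^2}.
\end{equation}

Since $y_m\ge-2\pi$, we can assume $r\ge1$. Let $\ell=\kappa r$ and
\[
\Phi(s)=\int_\R(A+j)_3\,dx_3,\qquad\bar\en(s)=\int_\R\en\,dx_3 .
\]
By symmetry $A_3=j_3=0$ on the wall, so $\Phi(0)=0$. For $|x_3|$ large $A+j=\nabla\Theta$, and hence $|\Phi'|\le\int|J\cdot\mathbf h|\,dx_3$. Finally $u\to\mp1$ as $x_3\to\pm\infty$, and Lemma \ref{L:phase} gives $|\Phi|\ge\pi-\min\{\pi,C\bar\en\}$. Integrating by parts we get, for any $s_0>0$,
\[
\int_0^\ell\chi|\Phi'|\,ds\ge\int_0^\ell\frac{2s}{\ell^2}|\Phi|\,ds\ge\pi-\frac{\pi s_0^2}{\ell^2}-\frac{2C}{s_0}\int_0^\ell(1-\chi)\,\bar\en\,ds .
\]
The same holds on $(-\ell,0)$. By \eqref{xi}, a large fixed $s_0$ yields \eqref{ym}.
\end{proof}

We can now apply the direct method.

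\begin{Lemma}\label{L:exist}
There is a solution of \eqref{eq} with $u(0)=0$ and linear energy growth, such that $|u|$ and $\en$ are invariant under $S$ and the reflections $M$, and
\begin{equation}\label{finite}
\int_{\R^3}\xi\,dx<\infty,\qquad\int_0^Ry_m\,dr\le C\quad\hbox{for all }R>0\hbox{ and all }m.
\end{equation}
\end{Lemma}
\begin{proof}
Given $L$, we minimize $E(\cdot\,;B_L)$ among symmetric pairs such that $u-u_0\in H^1_0(B_L)$, $a=A-A_0\in H^1(B_L)$ and $a\times\nu=0$ on $\partial B_L$. By truncation we can assume $|u|\le1$. By a symmetric gauge transformation equal to $1$ on $\partial B_L$ we can assume $\dv a=0$, and then $\|a\|_{H^1}\le C_L\|\curl a\|_{L^2}$. So a minimizer exists. By symmetric criticality it solves \eqref{eq} in $B_L$, and it is smooth there in this gauge.

We extend it by the model outside $B_L$, so that $\varphi\le0$. By dilation and mollification it is a limit of smooth symmetric perturbations, with $\en$ and $J$ converging in $L^1_{loc}$. Hence Lemma \ref{L:lower} applies, and \eqref{finite} holds with bounds independent of $L$. Since $(1-\cos\alpha)\en\le\xi+\chi|J\cdot\mathbf h|$, the energy in $B_R$ is at most $C(1+R)$. We let $L\to\infty$ and conclude by Remark \ref{R:adm} and Fatou's Lemma.
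\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mu$ be a limit at a scale $R_n\to\infty$ of the solution in Lemma \ref{L:exist}. It is a cone, and it is not zero because $u(0)=0$. Let $\a$ generate one of its rays, with multiplicity $\theta$. Let $U$ be a thin conical neighbourhood of this ray, intersected with $B_2\setminus B_1$.

By Theorem \ref{T:PS} and \eqref{tilt}, $\int_{R_nU}|J\times\a|=o(R_n)$. We can write $\en=\xi+J\cdot\mathbf v$, where at each point $\mathbf v=\cos\alpha\,\e_3\pm\chi\sin\alpha\,\mathbf h$. Using \eqref{finite} we get
\[
2\pi\theta R_n+o(R_n)=\int_{R_nU}\en\le\int_{R_nU}|\a\cdot\mathbf v|\,|J\cdot\a|+o(R_n).
\]
Since $|J\cdot\a|\le\en$, the supremum of $|\a\cdot\mathbf v|$ on $U$ must be $1$, however thin $U$ is. This forces $\a$ to lie in a wall and to make an angle $\alpha$ or $\pi-\alpha$ with $\e_3$.

The same inequality shows that $\int_{R_nU}(\en-|J\cdot\a|)=o(R_n)$. Therefore the ray contributes $2\pi\theta$ per unit length in $r$ to the integral of $\chi|J\cdot\mathbf h|$. By \eqref{finite}, each wall contains at most one ray, and this ray has multiplicity one.

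The symmetries act transitively on the walls, and $S$ exchanges the angles $\alpha$ and $\pi-\alpha$. Hence $\mu$ is $K_{k,\alpha}$ or its image under $x_3\mapsto-x_3$. The set of the limits as $R\to\infty$ is connected, so the limit is unique. Reflecting the solution if necessary, we obtain the Theorem.
\end{proof}

\section{Three dimensional periodic solutions}

We fix $P\in(0,\infty)^3$ and look for solutions on the dilated torus $L\T$, with $L$ large. Let $G$ be the group generated by $S_1,S_2,S_3$ and by the inversion $I(x)=2LP-x$. Its translations form the lattice $L\Lambda$, which has index $8$ in $G$, and $LN$ is the orbit of the segment $[0,LP]$.

\begin{Remark}\label{R:ansatz}
Given $\rho>1$, let $V_\rho$ be obtained from $V$ by cutting off $1-f$ and $1-\beta$, so that they vanish for $\sigma\ge\rho$. Its energy tends to $2\pi$ as $\rho\to\infty$.

Let $\gamma\subset L\T$ be a $G$-invariant embedded curve without horizontal tangents, oriented upwards, whose $2\rho$-neighbourhood is tubular. On this neighbourhood we take the pull back of the normal bundle of $\gamma$, with the normal connection, and we place $V_\rho$ in each normal disc. Near the boundary the section is parallel and of length one, and we use it to glue the trivial bundle outside.

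We obtain a Hermitian line bundle with a pair $X(\gamma)$. The group $G$ acts on the bundle and leaves the pair invariant. The action is linear for the elements which preserve $dx_1\wedge dx_2$, and antilinear for the others.
\end{Remark}

For $t\in(0,1]$ consider the function of period $4Lp_3$ which on $|s|\le2Lp_3$ equals $p_1|s|/p_3$, truncated below at $tLp_1$ and above at $(2-t)Lp_1$. Let $h_t$ be its convolution with an even mollifier. We denote by $\gamma^1_t$ the $G$-orbit of the curve
\[
s\mapsto(h_t(s),\,p_2s/p_3,\,s),
\]
which is invariant under $I$ and $S_1$. We define $\gamma_t^2$ by exchanging the roles of $x_1$ and $x_2$.

We choose the width of the mollifier large with respect to $\rho$, and then $t_0$ such that $t_0L$ is larger still and independent of $L$. For $t\in[t_0,1]$, Remark \ref{R:ansatz} applies to these curves. They are not longer than $LN$, and they are straight except for a set of bounded length. For $t=t_0$ they coincide with $LN$ outside two balls of bounded radius centred at the vertices.

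The curve $\gamma^1_1$ consists of straight lines. Modulo the vertical period $8Lp_3$, there is one of them in each plane $x_1\in Lp_1(2\Z+1)$, with direction alternately $(0,\pm p_2,p_3)$. We set $X_1=X(\gamma_1^1)$ and $X_2=X(\gamma_1^2)$, and we work on the bundle of $X_1$. Note that $I$ acts by $-1$ on the fibre over $LP$. Thus every continuous invariant section vanishes at $LP$.

\begin{Lemma}\label{L:path}
If $\rho=\rho(L)\to\infty$ slowly enough, there is a continuous path of invariant pairs from $X_1$ to $X_2$ along which $E\le(16\pi|P|+o(1))L$.
\end{Lemma}
\begin{proof}
For $i=1,2$ the pairs $X(\gamma^i_t)$ live on a $G$-bundle over $L\T\times[t_0,1]$. Parallel transport in $t$, with respect to an invariant connection, turns them into a path on a single bundle. Their energy is at most $8|P|L\,E(V_\rho)+C(\rho)$.

It remains to join $X(\gamma^1_{t_0})$ to $X(\gamma^2_{t_0})$. These pairs and their bundles coincide outside the two balls, which are exchanged by $I$. On a slightly larger ball centred at $0$ we trivialize each bundle by radial parallel transport of the value of the section at $0$. Then $S_3$ acts trivially on the fibres, while $S_1$ and $S_2$ act by conjugation.

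Near the boundary of the ball the two trivializations differ by a map $e^{i\phi}$, with $\phi\circ S_3=\phi$ and $\phi\circ S_1=2\pi n-\phi$ for some $n\in\Z$. Cutting off $\phi-\pi n$ radially, we extend this map equivariantly to the ball. The two bundles are now identified. Linear interpolation between the two pairs changes the energy by at most a constant $C(\rho)$, independent of $L$.
\end{proof}

From now on $\rho=\rho(L)=o(L)$ is chosen as in Lemma \ref{L:path}. The next Lemma plays the role of Lemma \ref{L:lower}.

\begin{Lemma}\label{L:alt}
Consider invariant $H^1$ pairs on $L_n\T$, with $L_n\to\infty$ and $E\le CL_n$. Let $\Gamma=(\Gamma_1,\Gamma_2,\Gamma_3)$ be a weak limit on $\T$ of the measures $\frac1{2\pi}L_n^2J(L_nx)dx$. Then $\Gamma_3(\T)=8p_3$, and
\[
|\Gamma_1|(\T)\ge8p_1\qquad\hbox{or}\qquad|\Gamma_2|(\T)\ge8p_2 .
\]
\end{Lemma}
\begin{proof}
We drop the index $n$. We mark by $0$ the quantities of $X_1$ and write $D=D_0-ia$. Since $J-J_0=\curl(a+j-j_0)$, we have $\int J_3=\int(J_0)_3=16\pi Lp_3$. This is the first statement.

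Below, integrals in $x_3$ are over the period $8Lp_3$, and $x'=(x_1,x_2)$, $P'=(p_1,p_2)$. Let $\Phi_0(x_1)$ be the primitive of $-\int(J_0)_2\,dx_3$ vanishing at $0$. It belongs to $2\pi\Z$ outside the $\rho$-neighbourhood of $Lp_1(2\Z+1)$, and across these points it changes alternately by $\mp2\pi$. We define
\[
\Phi(x')=\Phi_0(x_1)+\int(a+j-j_0)_3\,dx_3 .
\]
This function has periods $4Lp_1$ and $4Lp_2$, and it satisfies
\[
\partial_1\Phi=-\int J_2\,dx_3,\qquad\partial_2\Phi=\int J_1\,dx_3,\qquad\Phi(x')+\Phi(2LP'-x')=-2\pi .
\]
The last identity holds for $\Phi_0$, and the remaining term is odd by the invariance under $I$.

On the vertical lines which miss the tubes of $X_1$, the section of $X_1$ trivializes the bundle. There Lemma \ref{L:phase} gives $\dist(\Phi,2\pi\Z)\le C\int\en\,dx_3$. The functions $\Phi(L\,\cdot)$ are bounded in $BV_{loc}$, since their gradients are bounded in $L^1_{loc}$ and their mean is $-\pi$. So a subsequence converges in $L^1_{loc}$ to a periodic function $\Psi$ with values in $2\pi\Z$, such that $\Psi(x')+\Psi(2P'-x')=-2\pi$. On a period cell, $\partial_2\Psi$ and $\partial_1\Psi$ have total variation at most $2\pi|\Gamma_1|(\T)$ and $2\pi|\Gamma_2|(\T)$ respectively.

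Assume that both inequalities in the statement fail. A non constant periodic function of one variable with values in $2\pi\Z$ has variation at least $4\pi$ per period. Hence there are sets $\Sigma_1,\Sigma_2\subset\R$ of positive measure such that $\Psi$ is constant on the lines $x_1=c$ for $c\in\Sigma_1$, and on the lines $x_2=c$ for $c\in\Sigma_2$. By Fubini's Theorem, $\Psi$ equals a single constant $2\pi l$, $l\in\Z$, almost everywhere on $\Sigma_1\times\R$ and on $\R\times\Sigma_2$. Then $\Psi=-2\pi(l+1)$ on $(2p_1-\Sigma_1)\times\R$. This set meets $\R\times\Sigma_2$ in positive measure, so $2l=-1$, a contradiction.
\end{proof}

\begin{Proposition}\label{P:mp}
For $L$ large there is a $G$-invariant solution on $L\T$ with energy $(16\pi|P|+o(1))L$.
\end{Proposition}
\begin{proof}
Let $\HH$ be the space of invariant $H^1$ pairs $(u,D_0-ia)$ with $\dv a=0$. Every invariant pair is brought into $\HH$ by an invariant gauge transformation which depends continuously on the pair. So we can regard $X_1$, $X_2$ and the path in Lemma \ref{L:path} as lying in $\HH$.

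The invariance under $I$ implies that $a$ has zero mean, so $\|a\|_{H^1}\le C_L\|\curl a\|_{L^2}$. Hence $E$ is coercive on $\HH$. It satisfies the Palais--Smale condition because $H^1$ embeds compactly in $L^4$. By gauge invariance and symmetric criticality, its critical points are solutions.

Let $c_L$ be the infimum of $\max E$ over the paths in $\HH$ from $X_1$ to $X_2$. The functionals $M_i=\int|J_i|$ are continuous on $\HH$. At $X_1$ we have $M_1=0<M_2$, and at $X_2$ we have $M_2=0<M_1$. So every path contains a pair with $M_1/p_1=M_2/p_2$. If this pair has energy at most $CL$, Lemma \ref{L:alt} gives $M_i\ge(16\pi p_i-o(1))L$ for $i=1,2,3$. Then
\[
E\ge\int|J|\ge(M_1^2+M_2^2+M_3^2)^{1/2}\ge(16\pi|P|-o(1))L .
\]
Together with Lemma \ref{L:path}, this gives $c_L=(16\pi|P|+o(1))L$.

The energies of $X_1$ and $X_2$ are $(16\pi+o(1))L\,(p_i^2+p_3^2)^{1/2}$, with $i=2$ and $i=1$ respectively. They are smaller than $c_L$, and the mountain pass theorem applies.
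\end{proof}

To identify the limit of these solutions we discard a null set of parameters.

\begin{Lemma}\label{L:generic}
For almost every $P$, each stationary integral net $\mu$ in $\T$ with mass $8|P|$ satisfies $\int\tau_i^2\,d\mu=8p_i^2/|P|$ for $i=1,2,3$.
\end{Lemma}
\begin{proof}
The tori corresponding to different $P$ are identified by diagonal linear maps. The type of a net consists of its graph, its multiplicities and its homotopy class, so there are countably many types.

For a given type, let $m(P)$ be the infimum of the mass over the positions of the vertices. The mass is convex in these positions, so every stationary net of that type has mass $m(P)$. For each type we discard the points of the measurable set $Y=\{P\,|\,m(P)=8|P|\}$ which are not density points.

Let $P$ be one of the remaining parameters and $\mu$ a net as in the statement. Let $g(Q)$ be the mass of the image of $\mu$ in the torus with parameter $Q$. The smooth function $g(Q)-8|Q|$ vanishes at $P$ and is non negative on the set $Y$ of the type of $\mu$, which has density one at $P$. So its gradient vanishes at $P$. Since $p_i\partial_ig(P)=\int\tau_i^2\,d\mu$, the Lemma follows.
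\end{proof}

\begin{Proposition}\label{P:net}
Let $P$ be as in Lemma \ref{L:generic}. As $L\to\infty$, the limit at scale $L$ of the solutions in Proposition \ref{P:mp} is $N$, with multiplicity one and with flux one in the upward direction.
\end{Proposition}
\begin{proof}
Let $(\mu,\Gamma)$ be a limit. It is invariant, it has mass $8|P|$, and $P\in\spt\mu$ because $u(LP)=0$. By Lemma \ref{L:alt}, $\int|\tau_i|\,d\mu\ge8p_i$ for $i=3$ and for at least one other index. By Lemma \ref{L:generic}, equality holds for these indices in the Cauchy--Schwarz inequality $(\int|\tau_i|\,d\mu)^2\le\mu(\T)\int\tau_i^2\,d\mu$. Hence $|\tau_i|=p_i/|P|$ on $\spt\mu$ for two indices, and so for all three.

Since $|\tau_3|$ is constant, at each vertex the total multiplicity going up equals the one going down. Thus all the level sets of $x_3:\T\to\R/4p_3\Z$ are crossed the same number of times. This number is two, because $\int|\tau_3|\,d\mu=8p_3$. Each level set is a copy of $\R^2/\Lambda'$, where
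\[
\Lambda'=\{(4p_1n_1,4p_2n_2)\,|\,n_1+n_2\hbox{ even}\},
\]
and $S_3$ acts on it by $x'\mapsto-x'$. If a point $x'$ of the net is different from $-x'$, these two points account for both crossings, and the net is a single straight segment near each of them.

We follow the net downwards from $P$. As long as $x_3>0$ we have $0<x_1<2p_1$, so that $2x'\notin\Lambda'$ and the path is straight. It reaches $x_3=0$ at one of the points $x'=(0,0)$, $(2p_1,0)$, $(0,2p_2)$, $(2p_1,2p_2)$. At that level the net is $\{\pm x'\}$.

If $x'=(2p_1,2p_2)$, this set is not invariant under $S_1$. If $x'=(2p_1,0)$, then $x'\ne-x'$, so near this point the net is a segment with direction $(-p_1,p_2,p_3)$. The point is fixed by $S_1$, but the segment is not invariant under $S_1$. The point $(0,2p_2)$ is excluded in the same way using $S_2$.

Therefore $\spt\mu$ contains $[0,P]$, and by symmetry it contains $N$. Comparing the masses we get $\mu=\HH^1|_N$. Finally, $|\Gamma|\le\mu$ and $\Gamma_3(\T)=8p_3$ determine the flux.
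\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By the balancing condition in \eqref{cone}, a nonzero cone with at most four ends is a line of multiplicity one or two, or consists of three or four distinct rays of multiplicity one. The lines are blow-downs of planar solutions. Three rays cannot occur, since by Lemma \ref{L:persist} their fluxes would be $\pm1$ and could not have sum zero.

Let $\a_1,\dots,\a_4$ be distinct unit vectors with sum zero. The three vectors $\a_1+\a_i$, $i=2,3,4$, are mutually orthogonal, and at most one of them vanishes. Hence in suitable orthonormal coordinates the cone is $K_P$, with $p_1,p_2>0$ and $p_3\ge0$.

Let $P_n\to P$ be parameters for which Proposition \ref{P:net} holds. Choose $\kappa_n>0$ such that the lift to $\R^3$ of the corresponding net coincides with $K_{P_n}$ in $B_{5\kappa_n}$. If $L_n\to\infty$ fast enough, the lifts of the periodic solutions satisfy assumption $(b)$ of Lemma \ref{L:persist}, with $R_n=\kappa_nL_n$ and $K=K_P$. Any of their $C^\infty_{loc}$ limits is a solution with blow-down $K_P$.
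\end{proof}

\section{Asymptotic behaviour and Morse index}

In this last section we treat two cases at the same time.
\begin{itemize}
\item $(u,A)$ is an entire solution whose blow-down $\NN$ has multiplicity one on each ray.
\item $(u,A)$ is the periodic solution of Proposition \ref{P:net}, with $L$ large, and $\NN=LN$.
\end{itemize}
We denote by $d(x)$ the distance from the vertices of $\NN$ (from the origin in the first case). All constants are independent of $L$, and $d_0$ is a large constant which may increase from line to line.

\begin{Remark}\label{R:tube}
For any $\delta>0$, the set $Z\cap\{d>d_0\}$ is contained in $\{\dist(x,\NN)\le\delta d(x)\}$ if $d_0$ and $L$ are large. Moreover, if $x_n\in Z$ and $d(x_n)\to\infty$, the translates centred at $x_n$ satisfy assumption $(a)$ of Lemma \ref{L:persist}, with $R_n$ a small multiple of $d(x_n)$ and $K$ parallel to the nearest edge. In the first case these facts follow from Theorem \ref{T:PS}. In the second they follow from Proposition \ref{P:net} and Lemma \ref{L:persist}$(b)$.

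We fix $\kappa>0$ such that the sets $U=\{\dist(x,\hbox{edge})<\kappa d(x)\}$, one for each edge, are disjoint. Let $\chi$ be a cut-off function supported in $U$ and equal to $1$ where the distance from the edge is at most $\kappa d/2$. By \eqref{decay}, the flux of $\chi^2T$ through a cross section of $U$ equals $\mathbf t+O(e^{-cd})$, where $\mathbf t$ is its value at the middle of the edge, or its limit at infinity. The direction of $\mathbf t$ is that of the edge in the first case, and it tends to that of the edge as $L\to\infty$ in the second.

We choose coordinates in which $\e_3$ is parallel to $\mathbf t$ and the edge joins the heights $0$ and $\ell\le\infty$. On the slice $U_z=U\cap\{x_3=z\}$, $d$ is comparable to $\min\{z,\ell-z\}$. By construction,
\begin{equation}\label{orth}
\int_{U_z}\chi^2T_{3i}\,dx'=O(e^{-cd}),\qquad i=1,2 .
\end{equation}

For $d$ large the slice contains a zero of $u$, since it carries flux $\pm1$. By Lemma \ref{L:persist}$(a)$ and Theorem \ref{T:DHP}, as $d\to\infty$ the solution centred at this zero converges to a straight vortex with axis $\e_3$. By Lemma \ref{L:persist}$(i)$ and \eqref{decay}, on the slice $\en$ decays exponentially with the distance from the zero, uniformly in $z$.
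\end{Remark}

The next Lemma follows the convexity argument used in \cite{AM} for the decay of two dimensional solutions.

\begin{Lemma}\label{L:exp}
In $U\cap\{d>d_0\}$ the field $\psi_3=(D_3u,F_{31},F_{32},0)$ and its covariant derivatives are $O(e^{-cd})$. Moreover, every $\psi$ supported in $U\cap\{d>d_0\}$ satisfies
\begin{equation}\label{hardy}
\QQ(\psi)\ge c\int d^{-2}|\psi|^2 .
\end{equation}
\end{Lemma}
\begin{proof}
Let $q_z$ and $\LL_z$ be the two dimensional form and operator of Remark \ref{R:gap}, computed on the slice $U_z$. They act on the components $\psi'=(v,a_1,a_2)$. For $d$ large and $\psi'$ supported in $U_z$ we have
\begin{equation}\label{gap}
q_z(\psi')\ge c\|\psi'\|_{L^2}^2-C\sum_{i=1,2}(\psi',\chi\psi_i')_{L^2}^2 .
\end{equation}
To see this, split $\psi'$ by a partition of unity at a large fixed distance from the zero of $u$. For the inner part use Remark \ref{R:gap} and the convergence to the vortex. For the outer part note that the zero order terms of $q_z$ are close to $|\psi'|^2$ and that the $\psi_i'$ are small.

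Let $H(z)=\|\chi\psi_3'\|_{L^2(U_z)}^2$. The equation $\LL\psi_3=0$ gives $D_3^2\psi_3'=\LL_z\psi_3'$, and therefore
\[
H''\ge2q_z(\chi\psi_3')-Ce^{-cd}.
\]
For $i=1,2$ we have $T_{3i}=-2\psi_3'\cdot\psi_i'$. So \eqref{orth} and \eqref{gap} yield $H''\ge cH-Ce^{-cd}$. Since $H$ is bounded, the maximum principle gives $H\le Ce^{-cd}$, with a smaller $c$. The pointwise bounds follow from elliptic estimates for $\LL\psi_3=0$ and from \eqref{decay}.

For $i=1,2$, the equation $\LL\psi_i=0$ reads $\LL_z\psi_i'=D_3^2\psi_i'-(2iF_{i3}D_3u,0,0)$, where the factor $2i$ is the imaginary constant. By the commutation relations and the Bianchi identity, $D_3\psi'_i$ is a linear expression in $\psi_3$ and its first derivatives. Hence $\|\LL_z(\chi\psi_i')\|_{L^2}\le Ce^{-cd}$.

We decompose any $\psi'$ into its projection on the span of $\chi\psi_1',\chi\psi_2'$ and an orthogonal part, to which we apply \eqref{gap}. This gives $q_z(\psi')\ge-Ce^{-cd}\|\psi'\|_{L^2}^2$. The only other term of $\QQ$ without a sign is $-4a_3\langle D_3u,iv\rangle$, and it is $O(e^{-cd})|\psi|^2$. Thus
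\[
\QQ(\psi)\ge\int\big|\partial_3|\psi|\big|^2-Ce^{-cd}|\psi|^2 .
\]
Hardy's inequality on vertical lines gives \eqref{hardy} for $d_0$ large.
\end{proof}

\begin{Proposition}\label{P:ends}
In both cases the Morse index of $(u,A)$, with respect to all compactly supported perturbations, is finite, and in the second case it is bounded independently of $L$. In the first case, along each ray the solution converges exponentially, modulo gauge, to a straight vortex parallel to the ray.
\end{Proposition}
\begin{proof}
In the gauge $A_3=0$ we have $\partial_3(u,A)=\psi_3$. So the last statement follows from Lemma \ref{L:exp} and Remark \ref{R:tube}.

The operator $-\Delta+|u|^2$ is coercive. On the torus this is clear. On $\R^3$ it follows from Poincar\'e's inequality, since by monotonicity $|Z\cap B_R(x)|\le CR$ for all $x$ and $R$. Hence we can add to any perturbation an infinitesimal gauge transformation, depending linearly on it, so that $\dv a=\langle iu,v\rangle$. This does not change the second variation. It is therefore enough to bound the index of $\QQ$.

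We use the localization formula: if $\sum\chi_l^2=1$, then
\[
\QQ(\psi)=\sum_l\QQ(\chi_l\psi)-\sum_l\int|\nabla\chi_l|^2|\psi|^2 .
\]
We first show that \eqref{hardy} holds for every $\psi$ supported in $\{d>d_0\}$. Let $\lambda$ be a function with values in $[0,1]$ and $|\nabla\lambda|\le C/d$, equal to $0$ where $\dist(x,\NN)\le\kappa d/4$ and to $1$ where $\dist(x,\NN)\ge\kappa d/2$. Set $\chi_1=\cos(\frac\pi2\lambda^2)$ and $\chi_2=\sin(\frac\pi2\lambda^2)$. Then
\[
|\nabla\chi_1|^2+|\nabla\chi_2|^2\le C\lambda^2d^{-2}\le\tfrac14\chi_2^2+Cd^{-4}.
\]
Lemma \ref{L:exp} applies to $\chi_1\psi$, and $\QQ(\chi_2\psi)\ge\frac12\int|\chi_2\psi|^2$ by \eqref{decay}. The claim follows for $d_0$ large.

Now let $\chi_3^2+\chi_4^2=1$ be a partition with logarithmic cut-off functions, such that $\chi_3=1$ on $\{d\le d_0\}$, $\chi_3=0$ on $\{d\ge d_1\}$, and $|\nabla\chi_3|^2+|\nabla\chi_4|^2\le cd^{-2}$ with $c$ as in \eqref{hardy}. Here $d_1$ is independent of $L$. For every $\psi=(v,a)$ we obtain
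\[
\QQ(\psi)\ge\int|D(\chi_3v)|^2+|\nabla(\chi_3a)|^2-C|\chi_3\psi|^2 .
\]
The index of $\QQ$ is then at most that of the form on the right, which is a Dirichlet form on at most two balls of radius $d_1$. Since $|B|\le\frac12$, we can choose on these balls a gauge in which $A$ is bounded. So this index is bounded by a constant depending only on $d_1$ and $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $P$ be as in Lemma \ref{L:generic} and $\varepsilon=1/L$. Rescaling the solutions of Proposition \ref{P:mp} to $\T$, we obtain critical points of $E_\varepsilon$. Their bundles are isomorphic, since their Chern class is dual to $N$ oriented upwards. Their energy densities converge to $2\pi\HH^1|_N$ by Proposition \ref{P:net}, and their Morse index is bounded by Proposition \ref{P:ends}.
\end{proof}

\end{document}
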